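\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\G}{\Gamma}
\newcommand{\ba}{\backslash}
\newcommand{\bH}{\mathbb H}
\newcommand{\BR}{\mathrm{BR}}
\newcommand{\BMS}{\mathrm{BMS}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fz}{\mathfrak z}
\newcommand{\Om}{\Omega}

\begin{document}

\title{Classification of joinings for discrete subgroups of rank one groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected center-free simple Lie group of rank one, and let $\G_1<G$ be a Zariski dense discrete subgroup which is not a lattice. Suppose that $\G_1$ has finite Bowen--Margulis--Sullivan measure, or that it is of divergence type and has bounded geometry. We prove that every ergodic horospherical joining of its Burger--Roblin measure with that of an arbitrary discrete subgroup comes from a commensurability. This settles the joining problem for all Zariski dense geometrically finite groups in rank one.

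Some recurrence is necessary: the horocycle flow of a non-compact hyperbolic surface with injectivity radius bounded above and below is rigid if and only if its geodesic flow is ergodic.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By a theorem of Ratner \cite{Ra1}, ergodic joinings of horocycle flows on finite volume quotients of $\PSL_2(\mathbb R)$ are algebraic. Mohammadi and Oh \cite{MO} proved the first infinite volume version, for Zariski dense geometrically finite subgroups of $\PSL_2(\mathbb R)$ and $\PSL_2(\mathbb C)$. Warren \cite{Wa} extended it to $\operatorname{SO}(n,1)^\circ$ when both groups are convex cocompact, or have only cusps of full rank and critical exponent larger than $n-\frac54$. In another direction, Pan \cite{Pa} treated the Haar measure on $\mathbb Z$- and $\mathbb Z^2$-covers of closed surfaces. In this paper we prove a classification which contains these three infinite volume results and holds in every rank one group. We also show that it fails without recurrence.

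Let $G$ be a connected center-free simple Lie group of real rank one, with symmetric space $\bH$ and base point $o$. Let $U<G$ be a horospherical subgroup and $Z$ the center of $U$; in the real hyperbolic case $Z=U$. A conformal density for a discrete subgroup $\G<G$ determines two measures on $\G\ba G$: the $U$-invariant Burger--Roblin measure $m^{\BR}$ and the Bowen--Margulis--Sullivan measure $m^{\BMS}$ (see section \ref{s:ps}). When $\G$ is of divergence type, we use its Patterson--Sullivan density unless stated otherwise. For discrete subgroups $\G_1,\G_2$ we put $X_i=\G_i\ba G$, and let $G$ act diagonally on $X_1\times X_2$ from the right.

\begin{dfn}
A \emph{$U$-joining} is a non-zero $U$-invariant Borel measure on $X_1\times X_2$ whose two marginals are finite multiples of $m^{\BR}_1$ and $m^{\BR}_2$.
\end{dfn}

\begin{dfn}[Finite cover self-joining]
Let $h\in G$ be such that $\G'=\G_1\cap h^{-1}\G_2h$ has finite index in both $\G_1$ and $h^{-1}\G_2h$, and let $z\in Z$. A $U$-joining is a \emph{finite cover self-joining} if, for some such $h$ and $z$, it is a multiple of the image of $m^{\BR}_{\G'}$ under $\G'g\mapsto(\G_1g,\G_2hgz)$.
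\end{dfn}

\begin{dfn}\label{d:bg}
A discrete group $\G$ with limit set $\Lambda(\G)$ has \emph{bounded geometry} if the following holds. Whenever the points $g_no$ stay at bounded distance from the convex hull of $\Lambda(\G)$, there are a subsequence and a Zariski dense discrete group $\G_\infty<G$ such that
\begin{itemize}
\item each element of $\G_\infty$ is a limit of elements of $g_n^{-1}\G g_n$;
\item each accumulation point of the sets $g_n^{-1}\Lambda(\G)$ lies in $\Lambda(\G_\infty)$.
\end{itemize}
\end{dfn}

A non-trivial normal subgroup of a Zariski dense convex cocompact group, for instance of a cocompact lattice, has bounded geometry: take for $\G_\infty$ a conjugate of $\G$. So does the fundamental group of a manifold $\G\ba\bH$ whose injectivity radius is bounded above and below. Indeed, any Chabauty limit of conjugates of $\G$ satisfies the same bounds, and so has full limit set.

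Our main theorem is the following.

\begin{thm}[Joining classification]\label{main}
Let $\G_1<G$ be a Zariski dense discrete subgroup which is not a lattice. Assume that one of the following holds:
\begin{enumerate}
\item[(a)] the BMS measure of $\G_1$ is finite;
\item[(b)] $\G_1$ is of divergence type and has bounded geometry.
\end{enumerate}
Let $\G_2<G$ be any discrete subgroup, with any conformal density. Then every ergodic $U$-joining on $X_1\times X_2$ is a finite cover self-joining. In particular, if one exists, then $\G_1$ is commensurable with a conjugate of $\G_2$.
\end{thm}

Geometrically finite groups satisfy (a) \cite{Su,CI}, and so do some geometrically infinite groups \cite{Pe}. Hence we obtain:

\begin{cor}
Let $\G_1,\G_2<G$ be Zariski dense and geometrically finite, and not both lattices. Then every ergodic $U$-joining is a finite cover self-joining.
\end{cor}

There is no restriction here on the cusps or on the critical exponents, and $U$ need not be abelian. Case (b) reaches infinite BMS measures. It includes $\mathbb Z$- and $\mathbb Z^2$-covers of compact, or Zariski dense convex cocompact, real hyperbolic manifolds of any dimension \cite{Re}.

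The divergence hypothesis in (b) cannot be dropped. Call a Fuchsian group $\G$ \emph{rigid} if every Fuchsian group whose horocycle flow is measurably isomorphic to that of $\G$, for suitably scaled Haar measures, is commensurable with a conjugate of $\G$.

\begin{thm}[Rigidity dichotomy]\label{dich}
Let $S=\G\ba\bH^2$ be a non-compact hyperbolic surface with injectivity radius bounded above and below. Then $\G$ is rigid if and only if the geodesic flow of $S$ is ergodic for the Haar measure.

In particular, for $d\ge3$, every $\mathbb Z^d$-cover of a closed hyperbolic surface has an ergodic $U$-joining of Haar measures, with another surface, which is not a finite cover self-joining.
\end{thm}

Thus the restriction $d\le2$ in Pan's theorem is necessary. Theorem \ref{dich} is an analogue of the theorem of Astala and Zinsmeister on Mostow rigidity for Fuchsian groups \cite{AZ}. It suggests that divergence type alone should suffice in Theorem \ref{main}. We have not been able to prove this: groups of divergence type which have neither finite BMS measure nor bounded geometry remain open.

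We next describe the proofs. In case (a) we do not follow Ratner's scheme, and we use neither mixing nor a window lemma. Along a $U$-orbit, a self-joining carries two Patterson--Sullivan measures, one from each factor. Both have finite intensity, so by the $L^1$ mean ergodic theorem they are close in total variation after smoothing at a fixed scale. The Patterson--Sullivan measure on a horosphere determines the base point up to finite ambiguity, and a quantitative form of this fact (Proposition \ref{iso}) makes the self-joining algebraic. A relatively independent joining over $X_2$ then handles an arbitrary $\G_2$. The idea of recognizing a system from the magnifications of its measures appears, in another setting, in Hochman's work \cite{Ho}.

In case (b) the Patterson--Sullivan measure may be Lebesgue measure, and then it carries no information. Here we follow the outline of \cite{Ra1,FS,MO,Pa}: finite fibers, equivariance under the normalizer of $U$, and equivariance under the opposite horospherical group. The new input is a window lemma valid at all large scales (Lemma \ref{window}). It is obtained from short loops in $\G\ba\bH$, without symbolic dynamics. Short loops are also used in the classification of horospherical measures in \cite{LL,CK}. The joinings of Theorem \ref{dich} are built like the wave operators of scattering theory.

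\medskip
\noindent{\bf Notation.} We write $a\ll b$ if $a\le Cb$ for a constant $C$, and $a\asymp b$ if $a\ll b\ll a$. For a measure $\mu$ and a group element $g$, the image of $\mu$ under right translation by $g$ is $\mu\cdot g$.

\section{Basic properties of PS-measures}\label{s:ps}

\subsection{The group $U$}
Normalize the maximal sectional curvature of $\bH$ to be $-1$. Let $K$ be the stabilizer of $o$, let $A=\{a_s\}$ translate along a geodesic through $o$ at unit speed, and let $M$ be the centralizer of $A$ in $K$. The group $M$ is connected. We take
\[
U=\{g: a_sga_{-s}\to e\text{ as }s\to+\infty\},\qquad \theta_s(u)=a_{-s}ua_s .
\]
Let $\check U$ be the opposite horospherical group and $P=MA\check U$. Put $g^\pm=\lim_{s\to\infty}ga_{\pm s}o$. The stabilizers of $e^+$ and $e^-$ are $P$ and $MAU$, and $u\mapsto(gu)^+$ identifies $U$ with $\partial\bH-\{g^-\}$.

The Haar measure of $U$ satisfies $d\theta_s(u)=e^{Ds}du$ for some $D>0$. Fix a symmetric, subadditive, $M$-invariant norm on $U$ with $|\theta_su|=e^s|u|$, and let $B(T)=\{u:|u|\le T\}$. For $Y\in\fg=\operatorname{Lie}G$ put
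\[
Q_Y(u)=\Ad(u^{-1})Y .
\]
We use three standard facts.
\begin{itemize}
\item[(U1)] $Q_Y$ is a polynomial of bounded degree. It is bounded on $U$ if and only if $Y\in\fz=\operatorname{Lie}Z$.
\item[(U2)] $\theta_{-1}$ acts on $Z$ as a scalar less than $1$. So $z=z_0\theta_{-1}(z)$ has a solution $z\in Z$ for each $z_0\in Z$.
\item[(U3)] For $p\in P$, the element $a_{-s}pa_s$ is bounded if $p$ is, and tends to $e$ if $p$ does, uniformly in $s\ge0$.
\end{itemize}
Fix an $M$-invariant $\chi\in C_c(U)$ with $\chi\ge0$, $\chi(e)>0$, $\int\chi=1$ and $\supp\chi\subset B(1/4)$. The functions $\chi^s=e^{Ds}\chi\circ\theta_s$ form an approximate identity as $s\to\infty$.

\subsection{BMS and BR measures}
Let $\beta$ be the Busemann function. A conformal density of dimension $\delta>0$ for $\G$ is a family $\nu=\{\nu_p\}_{p\in\bH}$ of non-zero finite measures on $\partial\bH$ with $\gamma_*\nu_p=\nu_{\gamma p}$ for $\gamma\in\G$, and $d\nu_p/d\nu_q(\xi)=e^{-\delta\beta_\xi(p,q)}$. For $g\in G$ define a Radon measure on $U$ by
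\[
d\sigma_g(u)=e^{\delta\beta_{(gu)^+}(o,guo)}\,d\nu_o((gu)^+).
\]
It depends only on $x=\G g$, is weak-$*$ continuous in $x$, and satisfies
\begin{equation}\label{eq:sigma}
\sigma_{xv}(\varphi)=\int\varphi(v^{-1}u)\,d\sigma_x(u)\quad(v\in U),\qquad
\sigma_{xa_s}(\varphi)=e^{\delta s}\sigma_x(\varphi\circ\theta_s).
\end{equation}

Identify $G/MU$ with $\partial\bH\times\mathbb R$ by $g\mapsto(g^-,t=\beta_{g^-}(o,go))$. Let $\tau$ be the $M$-invariant lift to $G/U$ of $e^{\delta t}d\nu_o\,dt$. Put
\[
\tilde m^{\BR}(\psi)=\iint\psi(gu)\,du\,d\tau(gU),\qquad
\tilde m^{\BMS}(\psi)=\iint\psi(gu)\,d\sigma_g(u)\,d\tau(gU).
\]
These measures descend to $m^{\BR}$ and $m^{\BMS}$ on $\G\ba G$. The second is $AM$-invariant. The first is $MU$-invariant, and $m^{\BR}(Ea_s)=e^{(D-\delta)s}m^{\BR}(E)$. For $\psi,\varphi\ge0$, Fubini's theorem on each $U$-orbit in $G$ gives
\begin{equation}\label{eq:int}
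\int\psi(x)\sigma_x(\varphi)\,dm^{\BR}=\iint\psi(xu^{-1})\varphi(u)\,du\,dm^{\BMS}.
\end{equation}
In particular, $\int\sigma_x(\varphi)\,dm^{\BR}=|m^{\BMS}|\int\varphi$.

\subsection{Groups of divergence type}
A non-elementary group $\G$ is of divergence type if its Poincar\'e series diverges at the critical exponent $\delta$. We use the Hopf--Tsuji--Sullivan theorem \cite[Ch.~1]{Ro}. For such $\G$, the conformal density of dimension $\delta$ is unique up to a scalar, has no atoms, and has support $\Lambda(\G)$. Moreover $\G$ is ergodic on $(\partial\bH\times\partial\bH,\nu_o\times\nu_o)$, and $A$ is conservative and ergodic on $(\G\ba G/M,m^{\BMS})$. Groups with finite BMS measure are of divergence type, as are finite index subgroups of groups of divergence type.

Part (1) of the next lemma is well known; compare \cite{FS,Wi}.

\begin{lem}\label{basic}
Let $\G$ be Zariski dense and of divergence type.
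\begin{enumerate}
\item Proper algebraic subsets of $\partial\bH$, $U$ and $G$ are null for $\nu_o$, $\sigma_g$ and $\tilde m^{\BR}$ respectively.
\item If $m^{\BR}_\G$ is $U$-ergodic and $[\G:\G']<\infty$, then $m^{\BR}_{\G'}$ is $U$-ergodic.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $W\subset\partial\bH$ be an irreducible algebraic set of least dimension with $\nu_o(W)>0$. Distinct $\G$-translates of $W$ meet in null sets. By ergodicity $\bigcup_\gamma\gamma W\times\gamma W$ is conull, so $W$ is $\G$-invariant. By Zariski density $W=\partial\bH$. The claim for $\sigma_g$ follows.

The fibers of $g\mapsto g^-$ are cosets of the connected group $MAU$, and the conditional measures of $\tilde m^{\BR}$ on them are in the Haar class. A proper algebraic subset of $G$ meets each fiber in a null set or contains it. The latter happens only over a proper algebraic subset of $\partial\bH$.

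(2) The measure $m^{\BR}_{\G'}$ has at most $[\G:\G']$ ergodic components. The connected group $AM$ permutes them, and so fixes each. Each component is therefore defined by a $\G'$-invariant subset of $\partial\bH$, which must be conull.
\end{proof}

\begin{lem}\label{halve}
Let $\mu$ be $U$-ergodic, and let $W_z$ $(z\in Z)$ be a measurable family of $U$-invariant sets such that $\{z:w\in W_z\}$ is closed for each $w$. If $\mu(\bigcup_zW_z)>0$, then some $W_z$ is conull.
\end{lem}

\begin{proof}
For compact $C\subset Z$, the set $\bigcup_{z\in C}W_z$ is null or conull. By subdivision it is conull for a nested sequence of sets $C$ shrinking to a point $z$. The intersection of these conull sets is $W_z$.
\end{proof}

\section{Self-joinings when the BMS measure is finite}\label{s:self}

In this section and the next, $\G_1$ satisfies (a) and $\nu$ is its Patterson--Sullivan density. Put
\[
H=\{h\in G: h_*\nu_p=\nu_{hp}\text{ for all }p\in\bH\}.
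\]
A similar group is used in \cite{MO} to classify factors.

\begin{lem}\label{stab}
The group $H$ is discrete and $[H:\G_1]<\infty$. If $\sigma_g=c\,\sigma_{g'}$ with $c>0$, then $c=1$ and $Hg=Hg'$.
\end{lem}

\begin{proof}
The group $H$ is closed and contains $\G_1$, so its Lie algebra is an ideal. It preserves $\tilde m^{\BMS}$. If $H=G$, then $\tilde m^{\BMS}$ is a Haar measure and $\G_1$ is a lattice. So $H$ is discrete, and the index is finite because $0<|m^{\BMS}|<\infty$.

Let $h=gg'^{-1}$. Since $\nu$ has no atoms, $\sigma_g=c\,\sigma_{g'}$ means that $\nu_{hp}=c\,h_*\nu_p$ for all $p$. Then $h$ normalizes $H$, and it acts on $H\ba G$ multiplying the finite BMS measure by $c^{-2}$. Hence $c=1$ and $h\in H$.
\end{proof}

Let $X=H\ba G$, let $m$ be its BR measure, and scale $\nu$ so that $|m^{\BMS}|=1$ on $X$. Thus $\int\sigma_x(\varphi)\,dm=\int\varphi$, and $\sigma_x$ determines $x\in X$.

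\subsection{A mean ergodic theorem}
Let $\mu$ be an ergodic $U$-invariant measure on $X\times X_2$ with first marginal $m$. The measures
\[
\mu_s=e^{(\delta-D)s}\,\mu\cdot a_{-s}
\]
have the same properties. For $\varphi\in C_c(U)$ define
\[
T^\varphi_sF(w)=e^{(D-\delta)s}\int F(wua_s)\varphi(u)\,du .
\]
By \eqref{eq:sigma},
\begin{equation}\label{eq:T}
\text{if }F(x)=\sigma_x(\chi),\quad\text{then}\quad T^\varphi_sF(x)=\sigma_x(\varphi*\chi^s),
\end{equation}
where $\varphi*\chi^s(u)=\int\varphi(v)\chi^s(v^{-1}u)\,dv$.

\begin{lem}\label{mean}
If $F\in L^1(\mu)$ and $\mu(F)=0$, then $\|T_s^\varphi F\|_{L^1(\mu_s)}\to0$ as $s\to\infty$.
\end{lem}

\begin{proof}
The norm equals $\int\bigl|\int F(w\theta_s(u))\varphi(u)\,du\bigr|\,d\mu(w)$, which is at most $\|F\|_1\|\varphi\|_1$. For $F(w)=F_0(wv)-F_0(w)$ with $v\in U$, it is at most
\[
\|F_0\|_1\int|\varphi(u\,\theta_{-s}(v)^{-1})-\varphi(u)|\,du,
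\]
which tends to $0$. By ergodicity and the Hahn--Banach theorem, such functions span a dense subspace of $\{F:\mu(F)=0\}$.
\end{proof}

\subsection{PS-measures separate nearby points}
For $x,y\in X$ and $Y\in\fg$ put
\begin{align*}
\mathcal D_N(x,y)&=\int_{B(2)}|\sigma_{xu}(\chi^N)-\sigma_{yu}(\chi^N)|\,du,\\
p_n(Y)&=\sup_{u\in B(1)}\|\Ad(a_{-n})Q_Y(u)\| .
\end{align*}
Thus $\mathcal D_N$ compares $\sigma_x$ and $\sigma_y$ at resolution $e^{-N}$.

\begin{prop}\label{iso}
Let $\Om$ be a compact subset of $\{x\in\supp m:\sigma_x(\chi)>0\}$. There are $\eta_0,\eta,r,b>0$ with the following property. If $x\in\Om$, $\|Y\|\le\eta_0$, $N\ge r$ and $\mathcal D_N(x,x\exp Y)<b$, then $p_{N-r}(Y)\le\eta$.
\end{prop}

\begin{proof}
Let $3b_0=\inf_{x\in\Om}\sigma_x(B(1))>0$.

\medskip
\noindent{\bf Step 1:} There is a compact set $\Om'\subset X$ such that
\[
\sigma_x\{u\in B(1):xua_n\notin\Om'\}\le b_0\qquad(x\in\Om,\ n\ge0).
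\]
Lift $\Om$ to a compact set $\tilde\Om\subset G$. Let $O$ be a small compact neighborhood of $e$ in $P$. For $p\in O$ and $u\in B(1)$ we can write $u=pu'p'$, with $u'\in B(2)$ and $p'$ in a fixed compact subset of $P$. The frames $gu$ and $gpu'$ have the same forward endpoint, and their base points are at bounded distance. So $u\mapsto u'$ sends $\sigma_g|_{B(1)}$ to a measure bounded by a fixed multiple of $\sigma_{gp}$. By (U3) there is a compact set $O'\subset P$ with $gua_n\in gpu'a_nO'$ for all $n\ge0$.

Let $\Om'=\Om''O'$ with $\Om''\subset X$ compact. Integrating over $p$ and using the $A$-invariance of $m^{\BMS}$, we get for $g\in\tilde\Om$
\begin{align*}
\tau(gOU/U)\,&\sigma_g\{u\in B(1):Hgua_n\notin\Om'\}\\
&\ll\tilde m^{\BMS}\{g'\in\tilde\Om\,O\,B(2):Hg'a_n\notin\Om''\}\ll m^{\BMS}(X-\Om'').
\end{align*}
The implied constants do not depend on $n$ or $\Om''$. Also $\tau(gOU/U)$ is bounded below on $\tilde\Om$, because $gU\in\supp\tau$. Since $m^{\BMS}$ is finite, a large $\Om''$ will do.

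\medskip
\noindent{\bf Step 2:} Given a degree bound, there is $\kappa\in(0,1)$ such that
\[
\sigma_x\{u\in B(1):\|Q(u)\|\le\kappa\sup\nolimits_{B(1)}\|Q\|\}\le b_0
\]
for all $x\in\Om$ and all non-zero polynomials $Q:U\to\fg$ of bounded degree. Otherwise, passing to a limit of points and of normalized polynomials, some $\sigma_x$ would charge the zero set of a non-zero polynomial. This contradicts Lemma \ref{basic}(1).

\medskip
\noindent{\bf Step 3:} Choose $\eta>0$ so small that the compact set
\[
\mathcal C=\{(q,q\exp Y'):q\in\Om',\ \kappa\eta\le\|Y'\|\le\eta\}
\]
misses the diagonal of $X\times X$. By Lemma \ref{stab} and compactness, there are finitely many $\varphi_j\in C_c(U)$, supported in some $B(L)$ with $L\ge1$, such that $\sum_j|\sigma_q(\varphi_j)-\sigma_{q'}(\varphi_j)|$ is bounded below for $(q,q')\in\mathcal C$. The same holds with $\varphi_j*\chi^t$ in place of $\varphi_j$, uniformly for $t$ at least some $r$. Since $\sigma_q(\varphi*\chi^t)=\int\varphi(v)\sigma_{qv}(\chi^t)\,dv$, there is $b_1>0$ with
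\begin{equation}\label{eq:sep}
\int_{B(L)}|\sigma_{qv}(\chi^t)-\sigma_{q'v}(\chi^t)|\,dv\ge b_1\qquad((q,q')\in\mathcal C,\ t\ge r).
\end{equation}
Choose $\eta_0$ so that $p_n(Y)<\eta$ whenever $\|Y\|\le\eta_0$ and $0\le n\le\log L$.

\medskip
\noindent{\bf Step 4:} Let $y=x\exp Y$, and suppose that $p_{N-r}(Y)>\eta$. Then $p_n(Y)=\eta$ for some $n\in[\log L,N-r]$. We have $yua_n=xua_n\exp(\Ad(a_{-n})Q_Y(u))$. So by Steps 1 and 2 the set
\[
W=\{u\in B(1):(xua_n,yua_n)\in\mathcal C\}
\]
has $\sigma_x(W)\ge b_0$. Put $\Theta(v)=|\sigma_{xv}(\chi^N)-\sigma_{yv}(\chi^N)|$. By \eqref{eq:sigma}, the inequality \eqref{eq:sep} with $t=N-n$ becomes
\begin{equation}\label{eq:sep2}
\int_{uB(Le^{-n})}\Theta(v)\,dv\ge b_1e^{-\delta n}\qquad(u\in W).
\end{equation}
These balls lie in $B(2)$. If $u_0\in W\cap vB(Le^{-n})$, then
\[
\sigma_x(W\cap vB(Le^{-n}))\le\sigma_{xu_0}(B(2Le^{-n}))=e^{-\delta n}\sigma_{xu_0a_n}(B(2L))\le C_0e^{-\delta n},
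\]
where $C_0=\sup_{q\in\Om'}\sigma_q(B(2L))$. Integrating \eqref{eq:sep2} over $W$ against $\sigma_x$ gives $b_0b_1\le C_0\mathcal D_N(x,y)$. So we may take $b=b_0b_1/C_0$.
\end{proof}

\subsection{Self-joinings}

\begin{thm}\label{self}
Every ergodic $U$-joining $\mu$ on $X\times X$ is concentrated on $\{(x,xz):x\in X\}$ for some $z\in Z$.
\end{thm}

\begin{proof}
Scale $\mu$ so that its marginals are $m$ and $cm$. These are also the marginals of each $\mu_s$. Apply Lemma \ref{mean} to $\sigma_x(\chi)-c^{-1}\sigma_y(\chi)$. By \eqref{eq:T}, \eqref{eq:int} and the convergence $\varphi*\chi^s\to\varphi$ in $L^1(U)$, we obtain
\begin{equation}\label{eq:eps}
\epsilon_\varphi(s):=\int|\sigma_x(\varphi)-c^{-1}\sigma_y(\varphi)|\,d\mu_s(x,y)\longrightarrow0\qquad(\varphi\in C_c(U)).
\end{equation}

Consider the probability measures $d\omega_s=\sigma_x(\chi)\,d\mu_s$. The first marginal of $\omega_s$ is $\sigma_x(\chi)\,dm$, and the second is within $\epsilon_\chi(s)$ of this measure in total variation. So no mass escapes as $s\to\infty$. By \eqref{eq:eps}, every limit is concentrated on $\{\sigma_x=c^{-1}\sigma_y\}$. By Lemma \ref{stab}, $c=1$ and
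\begin{equation}\label{eq:diag}
\omega_s(\mathcal O)\to1\quad\text{for every neighborhood $\mathcal O$ of the diagonal.}
\end{equation}

Choose $\Om$ as in Proposition \ref{iso} with $\int_\Om\sigma_x(\chi)\,dm>0.9$, and let $\eta_0,\eta,r,b$ be the corresponding constants. We have $\sigma_x(\chi^N)=e^{(D-\delta)N}\sigma_{xa_N}(\chi)$, and $\mu_S$ is $U$-invariant. Hence
\[
\int\mathcal D_N\,d\mu_S=\operatorname{vol}(B(2))\,\epsilon_\chi(S-N).
\]
So we can fix $s_0$ such that $\omega_S\{x\in\Om,\ \mathcal D_{S-s_0}\ge b\}<0.1$ for all $S\geq s_0$.

Now use \eqref{eq:diag} and Proposition \ref{iso}. For all large $S$, a set of $\omega_S$-measure at least $1/2$ consists of points $(x,x\exp Y)$ with $p_{S-s_0-r}(Y)\le\eta$. For these points $p_S(Y)\le R$, where $R=\eta\|\Ad(a_{-s_0-r})\|$ does not depend on $S$. Define closed sets
\[
E(T)=\{(x,x\exp Y):\sup\nolimits_{B(T)}\|Q_Y\|\le R\}.
\]
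If $p_S(Y)\le R$, then $(x,x\exp Y)a_S\in E(e^S)$. Therefore
\[
\tfrac12\le\omega_S(E(e^S)a_{-S})=e^{-DS}\int_{E(e^S)}\sigma_x(\chi\circ\theta_{-S})\,d\mu .
\]
The function $\chi\circ\theta_{-S}$ is supported in $B(e^S/4)$, where $\int_{B(e^S/2)}\chi(v^{-1}u)\,dv=1$. Thus
\[
\sigma_x(\chi\circ\theta_{-S})\le\|\chi\|_\infty\int_{B(e^S/2)}\sigma_{xv}(\chi)\,dv .
\]
Since $E(T)B(T/2)\subset E(T/2)$ and $\mu$ is $U$-invariant, it follows that
\[
\tfrac12\le\|\chi\|_\infty\operatorname{vol}(B(1/2))\;\omega_0(E(e^S/2)).
\]
The sets $E(T)$ decrease, so their intersection has positive $\mu$-measure. By compactness of $\{\|Y\|\le R\}$ and (U1), this intersection lies in $\{(x,xz):x\in X,\ z\in Z\}$. Lemma \ref{halve} finishes the proof.
\end{proof}

\section{Joining classification when the BMS measure is finite}

We prove Theorem \ref{main}(a). Push the given ergodic joining forward to an ergodic joining $\mu$ on $X\times X_2$. Let $\nu'$ be the density of $\G_2$, with dimension $\delta'$, measures $\sigma'_y$ on $U$, and BR measure $m'$. Scale $\mu$ and $\nu'$ so that the marginals of $\mu$ are $m$ and $m'$. Both marginals are $U$-ergodic. Put $I=|m^{\BMS}_2|\in[0,\infty]$.

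\medskip
\noindent{\bf Step 1:} The density $\nu'$ has no atoms; in particular $I>0$.

If $\xi$ were an atom, the set $\{\G_2g:g^-=\xi\}$ would have positive $m'$-measure. The numbers $\beta_\xi(o,\gamma o)$ with $\gamma\in\operatorname{Stab}_{\G_2}(\xi)$ form a discrete subgroup of $\mathbb R$. Modulo this subgroup, $\beta_\xi(o,go)$ is a $U$-invariant function on that set, and it is not essentially constant. This contradicts ergodicity.

\medskip
\noindent{\bf Step 2:} After translating $\mu$ by an element of $Z\times\{e\}$, we have $\mu_1=\mu$ and $\delta'=\delta$.

The second marginal of $\mu_1$ is $e^{\delta-\delta'}m'$. Let $\mu^y$ and $\mu_1^y$ be the conditional probability measures of $\mu$ and $\mu_1$ over $y\in X_2$. The measure
\[
\int\mu^y\times\mu_1^y\times\mathrm{Dirac}_y\;dm'(y)
\]
on $X\times X\times X_2$ is $U$-invariant, and its two projections to $X\times X_2$ are multiples of $\mu$ and $\mu_1$. Since $\mu$ and $\mu_1$ are ergodic, almost every ergodic component has the same property. Fix such a component. Its projection to $X\times X$ is an ergodic joining, so Theorem \ref{self} gives $\mu_1=\mu\cdot(z_0,e)$ for some $z_0\in Z$. The constant of proportionality is $1$ because the first marginals agree.

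Now $(\mu\cdot(z,e))_1=\mu\cdot(z_0\theta_{-1}(z),e)$. By (U2) we may therefore arrange that $\mu_1=\mu$. Comparing second marginals gives $\delta'=\delta$.

\medskip
\noindent{\bf Step 3:} We have $I<\infty$, and $\sigma'_y=I\sigma_x$ for $\mu$-almost every $(x,y)$.

Let $f\in L^1(m')$ satisfy $0\le f(y)\le\sigma'_y(\chi)$, and let $\varphi\in C_c(U)$ be non-negative. Apply Lemma \ref{mean} to $f(y)-m'(f)\sigma_x(\chi)$ along integers $n$. Since $\mu_n=\mu$,
\[
T_n^\varphi f(y)\to m'(f)\sigma_x(\varphi)\quad\text{in }L^1(\mu).
\]
On the other hand, \eqref{eq:T} holds for $\sigma'$ because $\delta'=\delta$. So
\[
T^\varphi_nf(y)\le\sigma'_y(\varphi*\chi^n)\to\sigma'_y(\varphi).
\]
Hence $m'(f)\sigma_x(\varphi)\le\sigma'_y(\varphi)$ almost everywhere. By \eqref{eq:int}, the supremum of $m'(f)$ over all such $f$ is $I$. Thus $I<\infty$ and $I\sigma_x(\varphi)\le\sigma'_y(\varphi)$ almost everywhere. Both sides have integral $I\int\varphi$, so they are equal almost everywhere. Letting $\varphi$ run over a countable dense family proves the claim.

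\medskip
\noindent{\bf Step 4:} Conclusion.

By Steps 1 and 3, $\nu'$ is a $G$-translate of $I\nu$. After conjugating $\G_2$ we may assume that $\nu'=I\nu$. Then $\G_2\subset H$, with finite index because $I<\infty$. By Step 3 and Lemma \ref{stab}, $x$ is the image of $y$ in $X$ for $\mu$-almost every $(x,y)$.

So, for some $z\in Z$, the original joining is concentrated on the union of the sets $\{(\G_1g,\G_2hgz):g\in G\}$ with $h\in H$. There are finitely many such sets, and by ergodicity one of them is conull. It is a copy of $\G'\ba G$, where $\G'=\G_1\cap h^{-1}\G_2h$. The resulting $U$-invariant measure on $\G'\ba G$ projects to a multiple of $m_1^{\BR}$, so it is absolutely continuous with respect to $m^{\BR}_{\G'}$. By Lemma \ref{basic}(2) it is a multiple of $m^{\BR}_{\G'}$. \qed

\section{Window lemma in bounded geometry}\label{s:window}

In this section and the next, $\G=\G_1$ satisfies (b), $m$ is its BR measure, and $\mu$ is an ergodic $U$-joining on $X_1\times X_2$ with first marginal $m$. Put
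\[
f(\G g)=e^{-c_0d(\G go,\,\G o)},\qquad d\lambda_x(u)=f(xu)\,du .
\]
The $m$-measure of balls grows at most exponentially, so we can fix $c_0$ with $f\in L^1(m)$. Note that $f(xg)/f(x)$ lies between $e^{-c_0d(o,go)}$ and $e^{c_0d(o,go)}$. We also regard $f$ as a function on $X_1\times X_2$.

\subsection{Doubling and non-concentration}

\begin{lem}[Window lemma]\label{window}
For each compact $\Om\subset\supp m$ there are $T_0,C\ge1$ and $\kappa>0$ such that, for all $x\in\Om$, $T\ge T_0$ and $Y\in\fg$,
\[
\lambda_x(B(10T))\le C\,\lambda_x\{u\in B(T):\|Q_Y(u)\|\ge\kappa\sup\nolimits_{B(T)}\|Q_Y\|\}.
\]
In particular, $\lambda_x(B(10T))\le C\lambda_x(B(T))$.
\end{lem}

\begin{proof}
Suppose that the inequality fails with $C=n$ and $\kappa=1/n$, for $x_n\in\Om$, $T=e^{s_n}\to\infty$ and $Y_n\ne0$. After passing to a subsequence, the polynomials $Q_{Y_n}\circ\theta_{s_n}$, normalized to have supremum $1$ on $B(1)$, converge to some $Q\ne0$.

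Write $x_n=\G h_n$ with $h_n$ bounded, and put $g_n=h_na_{-s_n}$. We have $h_n^-\in\Lambda(\G)$, and there are bounded $v_n\in U$ with $(h_nv_n)^+\in\Lambda(\G)$. Both endpoints of $g_n\theta_{-s_n}(v_n)$ lie in $\Lambda(\G)$, and $\theta_{-s_n}(v_n)\to e$. So Definition \ref{d:bg} applies to $g_n$, and it gives a group $\G_\infty$ with $e^+\in\Lambda(\G_\infty)$.

Define $F_n$ on $\partial\bH$ by $F_n(k^+)=f(g_nka_{s_n})$ for $k\in K$. Let $\rho_n$ be the probability measure proportional to $F_n$ times the $K$-invariant measure. From $G=KP$ and (U3) we get
\begin{equation}\label{eq:F}
F_n(g^+)\asymp f(g_nga_{s_n})\quad\text{uniformly for $g$ in a compact subset of $G$.}
\end{equation}
This has two consequences.
\begin{enumerate}
\item If $h\in g_n^{-1}\G g_n$ lies in a fixed compact set, then $F_n(h\xi)\asymp F_n(\xi)$. Hence $h_*\rho_n$ is at most a fixed multiple of $\rho_n$.
\item For $u\in B(10)$ we have $F_n(u^+)\asymp f(x_n\theta_{s_n}(u))$. So ratios of $\lambda_{x_n}$-measures of subsets of $B(10T)$ are comparable to the corresponding ratios of $\rho_n$-measures.
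\end{enumerate}
Let $\rho$ be a limit of the $\rho_n$. By (1) its support is $\G_\infty$-invariant, and so contains $\Lambda(\G_\infty)$.

By minimality, finitely many translates of any non-empty open subset of $\Lambda(\G_\infty)$ cover $\Lambda(\G_\infty)$. Hence such a subset is Zariski dense in $\partial\bH$. Since $e^+\in\Lambda(\G_\infty)$, the open set $\{u^+:|u|<1,\ \|Q(u)\|>\kappa_0\}$ meets $\Lambda(\G_\infty)$ for some $\kappa_0>0$. Its $\rho_n$-measure is then bounded below for large $n$. By (2), this contradicts the choice of the sequence.
\end{proof}

\subsection{Generic points}
Fix $\Om$, with constants as in Lemma \ref{window}. For $F\in L^1(\mu)$ and $w=(x,y)$ with $x\in\Om$, put
\[
F^*(w)=\sup_{T\ge T_0}\frac1{\lambda_x(B(T))}\int_{B(T)}|F(wu)|\,du .
\]
Call a point $w=(x,y)\in X_1\times X_2$ \emph{generic} if, for all $F\in C_c(X_1\times X_2)$,
\begin{equation}\label{eq:gen}
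\lim_{s\to\infty}\frac{\int F(wu)\chi(\theta_{-s}u)\,du}{\int f(xu)\chi(\theta_{-s}u)\,du}=\frac{\mu(F)}{m(f)} .
\end{equation}

\begin{lem}\label{max}
For $\alpha>0$ we have $\int_{\{x\in\Om,\ F^*>\alpha\}}f\,d\mu\le C\alpha^{-1}\|F\|_1$. Moreover, $\mu$-almost every point is generic.
\end{lem}

\begin{proof}
Restrict the supremum to $T\le T_1$, and let $W$ be the resulting set. Fix $w=(x,y)$ and $L>0$. Vitali's covering lemma and the doubling property give
\[
\lambda_x\{u\in B(L):wu\in W\}\le C\alpha^{-1}\int_{B(L+T_1)}|F(wu)|\,du .
\]
Integrate over $w$, divide by $\operatorname{vol}B(L)$, and let $L\to\infty$ and then $T_1\to\infty$. This proves the inequality.

By doubling, the denominator in \eqref{eq:gen} is $\asymp\lambda_x(B(e^s))$ for $x\in\Om$ and large $s$. Let $F(w)=F_0(wv)-F_0(w)$, with $v\in U$ and $F_0$ continuous of compact support. Then the numerator is $o(\lambda_x(B(e^s)))$, because $|F_0|\ll f$ and $\chi$ is uniformly continuous. By ergodicity, these functions and $f$ span a dense subspace of $L^1(\mu)$. The maximal inequality now gives \eqref{eq:gen} almost everywhere on $\Om\times X_2$, for each $F\in L^1(\mu)$. It remains to exhaust $\supp m$ by compact sets and to use the separability of $C_c(X_1\times X_2)$.
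\end{proof}

The following is a variant of a lemma of \cite{MO}.

\begin{lem}\label{noZ}
Let $z\in Z-\{e\}$. Then $\mu$ is not invariant under $(e,z)$. Consequently, $(x,y)$ and $(x,yz)$ are never both generic.
\end{lem}

\begin{proof}
Suppose that $\mu$ is invariant under $(e,z)$. Then it is invariant under $(z,e)$, so its conditional probability measures over $X_2$ are $z$-invariant. Let $V$ be the one-parameter group through $z$. Averaging over $V/\langle z\rangle$, we write $m$ as an integral of $V$-invariant probability measures.

By Ratner's theorem \cite{Ra2}, each ergodic $V$-invariant probability measure on $\G\ba G$ is supported on a closed set $\G Lg$. Here $L$ is a closed connected subgroup, $\G\cap L$ is a lattice in $L$, $gVg^{-1}\subset L$, and $L$ belongs to a countable family. We have $L\ne G$, since $\G$ is not a lattice. So $\tilde m^{\BR}$ is concentrated on a countable union of proper algebraic sets $\{g:\Ad(g)\log z\in\operatorname{Lie}L\}$. This contradicts Lemma \ref{basic}(1).

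If $(x,y)$ and $(x,yz)$ are both generic, then \eqref{eq:gen} shows that $\mu$ is invariant under $(e,z)$.
\end{proof}

\section{Joining classification in bounded geometry}

\subsection{Nearby orbits do not drift apart}
Fix a compact set $\Om\subset\supp m$ with $m(\Om)>0$, and put $\alpha=1/(10C)$. For a compact set $E'$ of generic points, let
\[
E=\{w\in\Om\times X_2:(f1_{E'^c})^*(w)\le\alpha\}.
\]
By Lemma \ref{max}, we can make $\mu((\Om\times X_2)-E)$ as small as we wish by enlarging $E'$.

\begin{prop}\label{drift}
Suppose that $w_k=(x_k,y_k)$ and $w_k'=(x_kg_k,\,y_k\exp(Y_k)g_k)$ lie in $E$, and that $Y_k\to0$. Let $s_k\ge0$ be such that $a_sg_ka_{-s}\to e$ uniformly for $0\le s\le s_k$. Then
\[
\sup\nolimits_{B(e^{s_k})}\|Q_{Y_k}\|\to0 .
\]
\end{prop}

\begin{proof}
Suppose not. After passing to a subsequence and decreasing $s_k$, we may assume that the supremum equals a fixed $\eta>0$. Then $T=e^{s_k}\to\infty$.

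For $u\in B(3T)$ write $g_k\psi_k(u)=u\,p_k(u)$, with $\psi_k(u)\in U$ and $p_k(u)\in P$. Since $a_{s_k}g_ka_{-s_k}\to e$, the maps $\theta_{-s_k}\psi_k\theta_{s_k}$ tend to the identity in $C^1$ on $B(3)$. By (U3), $p_k\to e$ uniformly. So for large $k$ we have $\psi_k(B(T))\subset B(2T)\subset\psi_k(B(3T))$, and $\psi_k$ carries $\lambda_{x_k}$ to $\lambda_{x_kg_k}$ up to a factor of $2$. Moreover,
\begin{equation}\label{eq:pair}
w_k'\psi_k(u)=\bigl(x_ku,\ y_ku\exp Q_{Y_k}(u)\bigr)\,p_k(u).
\end{equation}

The $\lambda_{x_k}$-measure of the set of $u\in B(T)$ with $w_ku\notin E'$ or $w_k'\psi_k(u)\notin E'$ is at most
\[
\alpha\lambda_{x_k}(B(T))+2\alpha\lambda_{x_kg_k}(B(2T))\le5\alpha\lambda_{x_k}(B(3T)).
\]
As $5\alpha C<1$, Lemma \ref{window} gives $u_k\in B(T)$ such that both points lie in $E'$ and $\kappa\eta\le\|Q_{Y_k}(u_k)\|\le\eta$. Pass to a subsequence along which $Q_{Y_k}(u_k)\to Y\ne0$ and $w_ku_k\to(x,y)$. By \eqref{eq:pair}, both $(x,y)$ and $(x,y\exp Y)$ lie in $E'$.

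For each $v\in U$ we have $Q_Y(v)=\lim Q_{Y_k}(u_kv)$, and $u_kv\in B(2T)$ for large $k$. Polynomials of bounded degree satisfy $\sup_{B(2T)}\|Q\|\ll\sup_{B(T)}\|Q\|$. Hence $Q_Y$ is bounded, and $Y\in\fz$ by (U1). This contradicts Lemma \ref{noZ}.
\end{proof}

By (U1), the proposition has the following consequence:
\begin{equation}\label{eq:AM}
\begin{gathered}
\text{if $(x,y)$ and $(xg,\,y\exp(Y)g)$ lie in $E$, and if}\\
\text{$g\in AM$ and $Y\in\fg$ are small enough, then $Y\in\fz$.}
\end{gathered}
\end{equation}

\subsection{Finite fibers and $AM$-equivariance}
Take $g=e$ in \eqref{eq:AM}. By Lemma \ref{noZ}, the set of generic points of $E$ has discrete fibers over $X_1$. So the conditional measures $\mu_x$ of $\mu$ over $X_1$ have atoms with positive probability. The function $(x,y)\mapsto\mu_x(\{y\})$ is $U$-invariant, and hence constant. Thus $\mu_x$ is the uniform measure on a finite set $\Phi(x)\subset X_2$ of constant cardinality. We may take $\Phi$ to be $U$-equivariant on an invariant conull set.

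\begin{prop}\label{AM}
After translating $\mu$ by an element of $\{e\}\times Z$, we have $\Phi(xg)=\Phi(x)g$ almost everywhere, for each $g\in AM$.
\end{prop}

\begin{proof}
By Lusin's theorem there is a compact set $\Om_1$ of positive measure on which $\Phi$ is continuous and $\{x\}\times\Phi(x)\subset E$. If $g\in AM$ is close to $e$, then $\Om_1\cap\Om_1g^{-1}$ has positive measure. For $x$ in this set and $y\in\Phi(x)$, there is a uniformly small $Y$ with $y\exp(Y)g\in\Phi(xg)$. By \eqref{eq:AM}, $Y\in\fz$.

Apply Lemma \ref{halve} to the sets $\{(x,y):yzg\in\Phi(xg)\}$. We obtain $z_g\in Z$ such that
\[
\Phi(xg)=\Phi(x)z_gg\quad\text{almost everywhere.}
\]
By Lemma \ref{noZ}, $z_g$ is unique. The elements $g$ for which $z_g$ exists form an open subgroup of $AM$, which is therefore all of $AM$. The map $g\mapsto z_gg$ is a homomorphism.

Translating $\mu$ by $(e,z)$ conjugates this homomorphism by $z$. So by (U2) we may assume that $z_{a_1}=e$. Then each $z_gg$ commutes with $a_1$, which forces $z_g=e$.
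\end{proof}

Make this translation. After a change on a null set, we now have
\[
\Phi(\G g)=\Psi(g^-)\,g,
\]
where $\Psi$ is a measurable map from a $\G$-invariant conull subset of $\partial\bH$ to finite subsets of $X_2$, and $\Psi(\gamma\xi)=\Psi(\xi)\gamma^{-1}$. In particular, $\Phi$ is defined $m^{\BMS}$-almost everywhere.

\subsection{$\check U$-equivariance}

\begin{prop}\label{const}
The map $\Psi$ is essentially constant.
\end{prop}

\begin{proof}
Let $\phi\ge0$ be an $M$-invariant Lipschitz function of compact support on $X_1$ with $m^{\BMS}(\phi)=1$. Put $\Om_0=\supp\phi\cap\supp m$ and $\Om=\Om_0B(1)$. Since $\mu$, $f$ and $\chi$ are $M$-invariant, we may take $E'$, and hence $E$, to be $M$-invariant.

\medskip
\noindent{\bf Step 1:} For a suitable $E'$, there is a compact $M$-invariant set $\Om_2\subset\Om_0$ with $\int_{\Om_2}\phi\,dm^{\BMS}>0.9$, on which $\Phi$ is continuous and $\{x\}\times\Phi(x)\subset E$.

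By doubling, $F^*(wv)\le CF^*(w)$ whenever $v\in B(1)$ and both $w$ and $wv$ lie over $\Om$. Let $\mathcal B$ be the set of $x\in\Om$ such that $(f1_{E'^c})^*(x,y)>\alpha/C$ for some $y\in\Phi(x)$. By Lemma \ref{max}, $m(\mathcal B)$ is small if $E'$ is large. If $x\in\Om_0$ and $\{x\}\times\Phi(x)\not\subset E$, then $xB(1)\subset\mathcal B$. By \eqref{eq:int}, the set of such $x$ has BMS measure at most $\int_{\mathcal B}\sigma_x(\chi)\,dm$, which is small. Lusin's theorem now gives $\Om_2$.

\medskip
\noindent{\bf Step 2:} For $\nu_o^3$-almost every triple $(\xi,\xi',\zeta)$, Hopf's ratio theorem for $\phi1_{\Om_2}$ and $\phi$ holds along both geodesics $(\xi,\zeta)$ and $(\xi',\zeta)$. Choose $g\in G$ and $\check u\in\check U$ with $g^-=\xi$, $g^+=\zeta$ and $(g\check u)^-=\xi'$. Put $x=\G g$ and $x'=x\check u$.

The difference $\phi(xa_t)-\phi(x'a_t)$ decays exponentially, while $\int_0^\infty\phi(xa_t)\,dt=\infty$. So both orbits spend more than $90\%$ of the same weighted time in $\Om_2$. Hence there are $t_k\to\infty$ with $xa_{t_k},\,x'a_{t_k}\in\Om_2$.

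\medskip
\noindent{\bf Step 3:} Fix $y\in\Phi(x)$. Write $t=t_k$ and $g_k=a_{-t}\check ua_t$. By the uniform continuity of $\Phi$ on $\Om_2$, there are $Y_k\to0$ with $ya_t\exp(Y_k)g_k\in\Phi(x'a_t)$. Equivalently,
\begin{equation}\label{eq:last}
y\exp(Y_k')\,\check u\in\Phi(x'),\qquad\text{where }Y_k'=\Ad(a_t)Y_k .
\end{equation}
Apply Proposition \ref{drift} with $s_k=t-\sqrt t$. For large $k$ it gives
\[
\|\Ad(a_{-t})Q_{Y_k'}(v)\|\le1\qquad(v\in B(e^{-\sqrt t})).
\]

Let $\pi$ be the projection of $\fg$ onto $\operatorname{Lie}U$ along $\operatorname{Lie}P$. Since $\Ad(a_{-t})$ expands $\operatorname{Lie}U$ by at least $e^t$, we get $\|\pi Q_{Y_k'}\|\ll e^{-t}$ on $B(e^{-\sqrt t})$. These polynomials have bounded degree, so $\|\pi Q_{Y_k'}\|\ll e^{-t+O(\sqrt t)}$ on $B(1)$.

The linear map $Y\mapsto\pi Q_Y$ is injective. Indeed, if $\pi Q_Y=0$, then $\exp(\mathbb RY)$ fixes every point $v^+$ with $v\in U$, and so $Y=0$. Therefore $Y_k'\to0$, and \eqref{eq:last} gives $y\check u\in\Phi(x')$. Thus $\Phi(x')=\Phi(x)\check u$, that is, $\Psi(\xi')=\Psi(\xi)$.
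\end{proof}

\noindent{\bf Proof of Theorem \ref{main}(b).}
The constant value of $\Psi$ is a finite $\G_1$-invariant subset of $\G_2\ba G$. By the ergodicity of $\mu$ it is a single orbit $\G_2\ba\G_2h\G_1$. So $\G'=\G_1\cap h^{-1}\G_2h$ has finite index in $\G_1$, and $\mu$ is a multiple of the image of $m^{\BR}_{\G'}$ under $\G'g\mapsto(\G_1g,\G_2hg)$.

It remains to bound the index of $\G'$ in $h^{-1}\G_2h$. After conjugating $\G_2$, assume that $h=e$. Comparing second marginals gives
\[
\tilde m_2^{\BR}=c\sum_{\gamma\in\G_2/\G'}\gamma_*\tilde m_1^{\BR}\qquad\text{for some }c>0 .
\]
Comparing the scaling under $A$ shows that the density of $\G_2$ has dimension $\delta$. It is $\G'$-invariant, and $\G'$ is of divergence type, so it is a multiple of the density of $\G_1$. Hence all terms of the sum are equal, and $[\G_2:\G']<\infty$. \qed

\section{Non-algebraic joinings for transient surfaces}

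We prove Theorem \ref{dich}. Let $G=\PSL_2(\mathbb R)$. The Haar measure is the BR measure of the Lebesgue density. By Hopf's dichotomy \cite[Ch.~1]{Ro}, exactly one of the following holds on a hyperbolic surface: the geodesic flow is conservative and ergodic, or almost every geodesic leaves every compact set in both directions.

Suppose that the geodesic flow of $S$ is ergodic. Then $\G$ is of divergence type, with the Lebesgue density as its Patterson--Sullivan density, and the horocycle flow is ergodic \cite[Ch.~2]{Ro}. The group $\G$ has bounded geometry and is not a lattice. The graph of an isomorphism of horocycle flows is an ergodic joining, so $\G$ is rigid by Theorem \ref{main}(b).

Now suppose that the geodesic flow is not ergodic. Since $S$ has no cusps, it contains a simple closed geodesic $c$. Let $S_t=\G_t\ba\bH^2$ be obtained by cutting $S$ along $c$ and regluing with a twist of length $t$. The isometry $S-c\to S_t-c$ induces a measure preserving map $\iota$ of unit tangent bundles, which commutes locally with the right $G$-action.

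Let $\mathcal E\subset\G\ba G$ and $\mathcal E_t\subset\G_t\ba G$ be the sets of points whose backward geodesic leaves every compact set. They are $AU$-invariant, and $\mathcal E$ is conull. For $x\in\mathcal E$, the point
\[
\Phi(x)=\iota(xa_{-s})\,a_s
\]
does not depend on $s$ once $s$ is large. The same formula with $\iota^{-1}$ gives an inverse, so $\Phi$ is a bijection $\mathcal E\to\mathcal E_t$. It preserves the Haar measure, because it is a composition of measure preserving maps on each set of a countable partition. In particular $\mathcal E_t$ has positive measure, and so it is conull by Hopf's dichotomy.

Let $u\in U$. For large $s$, the element $\theta_{-s}(u)$ is close to $e$ and $xa_{-s}$ is far from $c$. Hence
\[
\Phi(xu)=\iota\bigl(xa_{-s}\theta_{-s}(u)\bigr)a_s=\iota(xa_{-s})\,\theta_{-s}(u)\,a_s=\Phi(x)u .
\]
So the horocycle flows of $S$ and $S_t$ are isomorphic for every $t$.

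Since $\Lambda(\G)=\partial\bH^2$, some closed geodesic crosses $c$ transversally. The length of its geodesic representative in $S_t$ is continuous in $t$ and tends to infinity as $t\to\infty$. If $\G_t$ is commensurable with a conjugate of $\G$, then this length is a rational multiple of the length of a closed geodesic of $S$. There are only countably many such numbers. So for some $t$ the group $\G_t$ is not commensurable with any conjugate of $\G$, and $\G$ is not rigid.

Finally, let $S$ be a $\mathbb Z^d$-cover of a closed surface with $d\ge3$. Its geodesic flow is not ergodic \cite{Re}, while its horocycle flow is ergodic \cite{BL}. The graph of $\Phi$ is then an ergodic $U$-joining which is not a finite cover self-joining. \qed

\end{document}
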